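\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hb}{\mathrm{H}^2_{\mathrm b}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ct}{\mathcal{C}_{\mathrm{temp}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\title[Selflessness and bounded cohomology]{Selflessness of reduced group $C^*$-algebras and second bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
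\subjclass[2020]{22D25, 46L05 (Primary) 20J06, 37A20, 20E06 (Secondary)}
\keywords{$C^*$-simplicity, selflessness, strict comparison, stable rank one, bounded cohomology, measure equivalence}

\begin{document}

\begin{abstract}
We prove that the reduced $C^*$-algebra of a countable $C^*$-simple group is selfless,
and thus has strict comparison and stable rank one,
whenever the group has nonzero second bounded cohomology with coefficients in a mixing or a tempered unitary representation.
The same holds for all its reduced twisted group $C^*$-algebras.

The cohomological hypothesis is invariant under measure equivalence.
It follows that every group measure equivalent to an acylindrically hyperbolic group has a reduced $C^*$-algebra of stable rank one,
and that $C^*$-simplicity is equivalent to selflessness for every group measure equivalent to
a nondegenerate free product with amalgamation over an amenable subgroup.
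\end{abstract}

\maketitle

\section{Introduction}

Fifty years after Powers \cite{Powers} proved that the reduced $C^*$-algebra of a nonabelian free group is simple,
the class of $C^*$-simple groups is rather well understood.
It has been characterized in terms of boundary actions \cite{BKKO,KK} and of averaging \cite{Haagerup,Kennedy},
and it is strictly smaller than the class of groups with the unique trace property,
as shown by the examples of Le~Boudec \cite{Boudec} and the amalgam studied by Ivanov and Omland \cite{IO}.
Much less is known about the structure of the simple $C^*$-algebras that arise in this way.
For example, stable rank one was considered for amalgams in \cite{DH,IO},
but it is not known whether it holds for all $C^*$-simple groups.

Recall that Robert \cite{Robert1} introduced a property of $C^*$-algebras called selflessness,
which in the tracial case implies simplicity, uniqueness of the trace, stable rank one, and strict comparison of positive elements.
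A central open problem is whether $C^*_r(G)$ is selfless for every nontrivial $C^*$-simple group $G$, see \cite[Problem~XCI]{STW}.
Amrutam, Gao, Kunnawalkam Elayavalli, and Patchell \cite{AGKP} settled the case of finitely generated free groups,
and Ozawa \cite{Ozawa} that of acylindrically hyperbolic groups and groups with a topologically free extreme boundary.
Positive answers have since been given for linear groups \cite{Vigdorovich},
groups with a faithful extreme boundary \cite{Arimoto},
free Burnside groups \cite{Cascioli},
and groups with rapid decay \cite{ACW}.
These results start either from a growth estimate or from a geometric description of the group that makes a ping-pong argument possible.

For $C^*$-simplicity itself there is also a criterion that involves no geometry.
Breuillard, Kalantar, Kennedy, and Ozawa \cite[Theorem~1.5]{BKKO} showed that a group with trivial amenable radical
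is $C^*$-simple if it has nontrivial bounded cohomology with mixing coefficients.
In this article we show that, in degree two, bounded cohomology gives selflessness.
Our main result, Theorem~\ref{thm:main}, concerns a countable group $G$ with a unitary representation $\pi$ such that $\Hb(G,\pi)\neq 0$.
It says that \emph{$C^*_r(G)$, and every reduced twisted group $C^*$-algebra of $G$, is selfless,
provided that either $\pi$ is mixing and $G$ has no nontrivial finite normal subgroup,
or $\pi$ is weakly contained in the regular representation and $G$ is $C^*$-simple.}

The first case answers the above problem for the whole class $\cC$ of Monod and Shalom \cite{MS06}.
This class contains the acylindrically hyperbolic groups, so we obtain a new proof of Ozawa's theorem for these groups,
and it also contains all groups measure equivalent to them.
The second case covers, for instance, all $C^*$-simple groups that are measure equivalent to a nondegenerate amalgam over an amenable subgroup.
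The example of Ivanov and Omland shows that $C^*$-simplicity cannot be weakened to the unique trace property in this case.
We make no assumption of exactness or finite generation.

The proof has two parts.
In Section~\ref{sec:powers} we introduce a combinatorial notion, called a Powers set,
which is a variation on the Powers groups of de~la~Harpe \cite{Harpe}.
We show by a direct estimate that it yields strict comparison,
and selflessness then follows from a recent theorem of Robert \cite{Robert2}.
In contrast to Ozawa's property $\mathrm{P}_{\mathrm{PHP}}$ from \cite{Ozawa},
no relation is required between the number of group elements involved and the size of the error.

In Section~\ref{sec:cocycles} we construct a Powers set from a bounded cohomology class.
Following Burger and Monod \cite{BM}, we represent the class by a cocycle on the Poisson boundary.
Its primitives of norm at most that of the cocycle form a compact convex set,
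and the Powers set is cut out by a thin slice of this set.
The applications are collected in Section~\ref{sec:me}.
We do not solve the problem for all $C^*$-simple groups.
In particular, the argument relies on double ergodicity and does not apply to bounded cohomology in higher degrees.

\section{Preliminaries}

All groups in this article are countable and discrete, and all Hilbert spaces are separable.

Let $\sigma\colon G\times G\to\mathbb{T}$ be a normalized $2$-cocycle on a group $G$.
The reduced twisted group $C^*$-algebra $C^*_r(G,\sigma)$ is generated by the unitaries $\lambda_\sigma(g)$ on $\ell^2(G)$ given by
$\lambda_\sigma(g)\delta_h=\sigma(g,h)\delta_{gh}$.
It has the faithful tracial state $\tau(a)=\langle a\delta_e,\delta_e\rangle$, and we write $\|a\|_2=\tau(a^*a)^{1/2}$.
For trivial $\sigma$ we get the left regular representation $\lambda$ and the algebra $C^*_r(G)$.
By results of Haagerup \cite[Theorem~4.5]{Haagerup} and Kennedy \cite{Kennedy},
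if $G$ is $C^*$-simple, then for every finite $F\subseteq G\setminus\{e\}$ and every $\eps>0$ there are $g_1,\dotsc,g_N\in G$ such that
\begin{equation}\label{eq:averaging}
\Big\|\frac1N\sum_{i=1}^N\lambda(g_i^{-1}fg_i)\Big\|<\eps\quad\text{for all } f\in F.
\end{equation}

Next, let $A$ be a unital $C^*$-algebra with a faithful tracial state $\tau$, and denote the trace $\operatorname{Tr}\otimes\tau$ on $M_n(A)$ by $\tau$ as well.
For positive matrices $a,b$ over $A$, we write $a\precsim b$ if $x_k^*bx_k\to a$ for some sequence $(x_k)$.
We use the standard properties of this relation, see e.g.\ \cite[Section~1]{Phillips}.
In particular, $a+b\precsim a\oplus b$, and the reverse relation holds if $ab=0$.
Moreover, $a\leq b+t1$ implies $(a-t)_+\precsim b$, and $a\precsim b$ holds as soon as $(a-t)_+\precsim b$ for all $t>0$.
Set $d_\tau(a)=\lim_k\tau(a^{1/k})$, which is the trace of the support projection of $a$.
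Then $A$ has \emph{strict comparison} with respect to $\tau$ if $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$ for all $n$ and all $a,b\in M_n(A)_+$.

The pair $(A,\tau)$, with $A\neq\mathbb{C}$, is called \emph{selfless} if the diagonal embedding of $A$ into some ultrapower
extends to a trace-preserving embedding of the reduced free product $(A,\tau)*(A,\tau)$.
We only need the following results of Robert, see \cite[Theorem~3.1]{Robert1} and \cite[Theorem~1.1]{Robert2}.

\begin{theorem}\label{thm:robert}
The pair $(A,\tau)$ is selfless if and only if $A$ is simple and infinite-dimensional,
$\tau$ is its only tracial state, and $A$ has strict comparison with respect to $\tau$.
In this case $A$ has stable rank one.
\end{theorem}

A unitary representation $(\pi,\cH)$ of $G$ is \emph{mixing} if its matrix coefficients vanish at infinity,
and \emph{tempered} if it is weakly contained in $\lambda$.
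We refer to \cite{Monod} for the bounded cohomology group $\Hb(G,\pi)$.
If $N$ is an amenable normal subgroup of $G$, then by \cite[Corollary~7.5.10]{Monod},
\begin{equation}\label{eq:inflation}
\Hb(G,\pi)\cong\Hb(G/N,\pi^N),
\end{equation}
where $\pi^N$ is the subrepresentation on the $N$-invariant vectors.

\begin{definition}
A group $G$ belongs to the class $\cC$ of Monod and Shalom \cite{MS06} if $\Hb(G,\pi)\neq 0$ for some mixing representation $\pi$.
We say that $G$ belongs to $\Ct$ if $\Hb(G,\pi)\neq 0$ for some tempered representation $\pi$.
\end{definition}

By \eqref{eq:inflation}, the groups in both classes are nonamenable, and the groups in $\cC$ have finite amenable radical.

Fix a symmetric probability measure $\mu$ on $G$ with full support.
Let $w_n=s_1\dotsm s_n$ be the random walk with independent increments $s_i$ of law $\mu$, and let $(B,\nu)$ be its Poisson boundary.
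The measure $\nu$ is $\mu$-stationary and quasi-invariant, and the following facts hold.
\begin{itemize}
\item[(B1)] For every measurable $E\subseteq B$, the sequence $\nu(w_n^{-1}E)$ converges almost surely to $0$ or $1$, and the limit is $1$ with probability $\nu(E)$.
This is the martingale convergence theorem.
\item[(B2)] If $G$ acts by linear isometries on a separable Banach space, and $K$ is a nonempty invariant weak$^*$ compact convex subset of the dual,
then there is a measurable equivariant map $B\to K$, see \cite{Zimmer}.
\item[(B3)] For every unitary representation $(\pi,\cH)$, every equivariant element of $L^\infty(B^2,\cH)$ is constant, see \cite{Kaimanovich}.
\item[(B4)] $\Hb(G,\pi)$ is isomorphic to the space of alternating equivariant functions $c\in L^\infty(B^3,\cH)$ that satisfy
\[
c(x,y,z)-c(b,y,z)+c(b,x,z)-c(b,x,y)=0
\]
almost everywhere, see \cite{BM,Kaimanovich}.
\end{itemize}

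Finally, a compact $G$-space $Y$ is a \emph{$G$-boundary} if the orbit closure of every probability measure on $Y$ contains all point masses.
If $G$ acts affinely on a compact convex set that has no nonempty proper closed convex invariant subset,
then the closure of the set of extreme points is a $G$-boundary \cite[Theorem~III.2.3]{Glasner}.

\section{Powers sets and strict comparison}\label{sec:powers}

\begin{definition}\label{def:powers}
A subset $V$ of an infinite group $G$ is called a \emph{Powers set} if
\begin{itemize}
\item[(i)] for every $\eps>0$ there exist $h_1,\dotsc,h_N\in G$ such that for each $t\in G$,
there are at most $\eps N$ indices $i$ with $h_it\notin V$,
\item[(ii)] for every finite $F\subseteq G\setminus\{e\}$ there exists $g\in G$ such that $fgV\cap gV=\varnothing$ for all $f\in F$.
\end{itemize}
\end{definition}

In the definition of a Powers group \cite{Harpe}, the set that is displaced by $F$ may depend on $F$ in an arbitrary way.
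Here it is a translate of one fixed set, so the number $N$ does not depend on $F$.

Throughout this section, $V$ is a Powers set in $G$ and $A=C^*_r(G,\sigma)$ for some $2$-cocycle $\sigma$.
Let $P_g$ denote the projection of $\ell^2(G)$ onto $\ell^2(gV)$.
If $h_1,\dotsc,h_N$ are as in (i), $g_1,\dotsc,g_N\in G$ are arbitrary, and $u_i=\lambda_\sigma(g_ih_i)$,
then $u_i^*P_{g_i}u_i$ is the projection onto $\ell^2(h_i^{-1}V)$. Therefore
\begin{equation}\label{eq:large}
\frac1N\sum_{i=1}^N\|(1-P_{g_i})u_i\xi\|^2\leq\eps\|\xi\|^2\quad\text{for all }\xi\in\ell^2(G).
\end{equation}
Condition (ii) says that $P_g\lambda_\sigma(f)P_g=0$ for $f\in F$.
By approximation, for every finite $S\subseteq A$ and every $\eta>0$ there is thus some $g\in G$ with
\begin{equation}\label{eq:narrow}
\|P_gsP_g-\tau(s)P_g\|\leq\eta\quad\text{for all }s\in S.
\end{equation}

The first lemma is the classical argument of Powers.

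\begin{lemma}\label{lem:simple}
The algebra $A$ is simple, and $\tau$ is its only tracial state.
\end{lemma}

\begin{proof}
Let $s\in A$ satisfy $\|s\|\leq1$ and $\tau(s)=0$, and let $\eps>0$.
Choose $h_1,\dotsc,h_N$ as in (i) and $g$ with $\|P_gsP_g\|\leq\eps$, and set $u_i=\lambda_\sigma(gh_i)$.
For unit vectors $\xi,\xi'$ we have
\[
|\langle su_i\xi,u_i\xi'\rangle|\leq\eps+\|(1-P_g)u_i\xi\|+\|(1-P_g)u_i\xi'\|,
\]
so \eqref{eq:large} gives $\|\frac1N\sum_iu_i^*su_i\|\leq\eps+2\sqrt\eps$.
Hence, for every $a\in A$, the closed convex hull of the unitary conjugates of $a$ contains $\tau(a)1$.
Since $\tau$ is faithful, both statements follow.
\end{proof}

We now show that elements of small trace norm can be moved below any given positive element.
The idea is to add up the unitaries $u_i$ with rapidly decreasing coefficients.
When the sum is cut down by $P_{g_i}$, the later terms are then small because of their coefficients,
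and the earlier terms can be made small by the choice of $g_i$.

\begin{proposition}\label{prop:small}
For every nonzero $b\in A_+$ there exists $\delta>0$ such that $(a-t)_+\precsim b$
whenever $a\in A_+$ and $t>0$ satisfy $\|a\|_2\leq\delta t$.
\end{proposition}

\begin{proof}
We may assume that $\|b\|\leq 1$, and we set $\theta=\tau(b)\in(0,1]$.
Choose $h_1,\dotsc,h_N$ as in Definition~\ref{def:powers}~(i) for $\eps=\theta^2/16$, and define
\[
r=\theta/5,\qquad \kappa=\theta r^N/4,\qquad \delta=\kappa/\sqrt2.
\]
These constants depend only on $b$.

Let $a\in A_+$ be nonzero.
Using \eqref{eq:narrow}, we choose $g_1,\dotsc,g_N$ one after the other, so that with $u_i=\lambda_\sigma(g_ih_i)$ and $P_i=P_{g_i}$ we have
\begin{equation}\label{eq:choice}
\|P_ibP_i-\theta P_i\|\leq\theta/8
\quad\text{and}\quad
\|P_ibu_ja\|\leq2\|a\|_2\ \text{ for all }j<i.
\end{equation}
The second condition can be arranged because $\|P_ibu_ja\|^2=\|P_is_jP_i\|$,
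where the element $s_j=bu_ja^2u_j^*b$ is already determined and satisfies $\tau(s_j)\leq\|a\|_2^2$.
Set $x=\sum_{j=1}^Nr^ju_j$.

Take $\xi\in\ell^2(G)$ and write $\zeta=a\xi$.
By \eqref{eq:large} there is an index $i$ with $\|(1-P_i)u_i\zeta\|\leq\frac\theta4\|\zeta\|$, and then $\|P_iu_i\zeta\|\geq\frac9{10}\|\zeta\|$.
It follows that
\[
\|P_ibu_i\zeta\|\geq\|P_ibP_iu_i\zeta\|-\|(1-P_i)u_i\zeta\|
\geq\Big(\frac{7\theta}8\cdot\frac9{10}-\frac\theta4\Big)\|\zeta\|\geq\frac\theta2\|\zeta\|.
\]
Since $\sum_{j>i}r^j\leq r^i\theta/4$ and $\sum_{j<i}r^j\leq1/4$, we get from \eqref{eq:choice} that
\[
\|bxa\xi\|\geq\|P_ibx\zeta\|
\geq r^i\frac\theta2\|\zeta\|-r^i\frac\theta4\|\zeta\|-\frac12\|a\|_2\|\xi\|
\geq\kappa\|a\xi\|-\|a\|_2\|\xi\|.
\]
The last expression does not involve $i$. As $\xi$ was arbitrary, we obtain the operator inequality
\[
\kappa^2a^2\leq2ax^*b^2xa+2\|a\|_2^2\,1.
\]
If $\|a\|_2\leq\delta t$, then $a^2\leq2\kappa^{-2}ax^*b^2xa+t^21$, and hence $(a^2-t^2)_+\precsim b$.
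Finally, $(a-t)_+\precsim(a^2-t^2)_+$ by functional calculus.
\end{proof}

To pass from here to strict comparison, we compare in the von~Neumann algebra and absorb the error by Proposition~\ref{prop:small}.
This way of separating a tracially large part from a tracially small one is familiar from the work of Matui and Sato \cite{MatuiSato}.

\begin{theorem}\label{thm:powers}
If $G$ has a Powers set, then $(C^*_r(G,\sigma),\tau)$ is selfless for every $2$-cocycle $\sigma$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:simple} and Theorem~\ref{thm:robert}, it is enough to prove strict comparison.
Let $a,b\in M_n(A)_+$ satisfy $d_\tau(a)<d_\tau(b)$.

We first set aside a small part of $b$.
As $M_n(A)$ is simple, unital, and infinite-dimensional, each of its nonzero hereditary subalgebras is infinite-dimensional,
and so contains arbitrarily many pairwise orthogonal nonzero positive elements.
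Thus there is a positive element $y$ of norm one in $\overline{bM_n(A)b}$ with $d_\tau(y)<d_\tau(b)-d_\tau(a)$.
Let $\varphi(s)=\min\{2s,1\}$, and set
\[
b_0=(1-\varphi(y))\,b\,(1-\varphi(y))\in\overline{bM_n(A)b}.
\]
Then $b_0$ is orthogonal to $(y-\frac12)_+$.
Comparing range projections in the identity $b^{1/2}=(1-\varphi(y))b^{1/2}+\varphi(y)b^{1/2}$ gives
$d_\tau(b_0)\geq d_\tau(b)-d_\tau(y)>d_\tau(a)$.
Choose pairwise orthogonal nonzero positive elements $y_1,\dotsc,y_n$ in the hereditary subalgebra generated by $(y-\frac12)_+$,
and let $b_i\in A_+$ be a nonzero diagonal entry of $y_i$. Then
\begin{equation}\label{eq:split}
b_0\oplus b_1\oplus\dotsb\oplus b_n\precsim b_0+y_1+\dotsb+y_n\precsim b.
\end{equation}

Since $\tau$ is the only tracial state on $A$, the weak closure $M$ of $A$ is a finite factor.
So there is a partial isometry $v\in M_n(M)$ such that $v^*v$ is the support of $a$ and $vv^*$ lies below the support of $b_0$.
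The element $va^{1/2}$ then belongs to the $\|\cdot\|_2$-closure of $b_0M_n(A)$.
Consequently, we can find $z\in b_0M_n(A)$ for which $\tau(|a-z^*z|)$ is as small as we like.

Set $q=(a-z^*z)_+$, and let $q_1,\dotsc,q_n\in A_+$ be the diagonal entries of $nq$.
Then $q\leq q_1\oplus\dotsb\oplus q_n$, and since $\|q\|\leq\|a\|$, we have $\|q_i\|_2^2\leq n^2\|a\|\,\tau(|a-z^*z|)$.
Given $t>0$, Proposition~\ref{prop:small} therefore allows us to choose $z$ so that $(q_i-t)_+\precsim b_i$ for $i=1,\dotsc,n$. Now
\[
a\leq z^*z+q\leq z^*z+\big((q_1-t)_+\oplus\dotsb\oplus(q_n-t)_+\big)+t1,
\]
and $z^*z\precsim b_0$. Thus \eqref{eq:split} gives $(a-t)_+\precsim b$.
As $t$ was arbitrary, $a\precsim b$.
\end{proof}

\section{Powers sets from bounded cocycles}\label{sec:cocycles}

In this section $(\pi,\cH)$ is a unitary representation of $G$ without nonzero invariant vectors, and we assume that $\Hb(G,\pi)\neq0$.
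We fix a cocycle $c\in L^\infty(B^3,\cH)$ as in (B4), normalized so that $\|c\|_\infty=1$.
Integrals over $B$ are taken with respect to $\nu$ unless another measure is indicated.

Recall that for $\psi\in L^\infty(B,\cH)$, the function $v\mapsto\|\psi-v\|_\infty$ on $\cH$ has a unique minimizer,
called the \emph{circumcenter} of $\psi$, and that every minimizing sequence converges to it.

\begin{lemma}\label{lem:center}
Let $\psi\in L^\infty(B^3,\cH)$ be equivariant.
Then for almost all $(x,y)\in B^2$, the function $\psi(x,y,\cdot)$ has circumcenter $0$ and norm $\|\psi\|_\infty$.
\end{lemma}

\begin{proof}
The circumcenter depends measurably on $(x,y)$, since a minimizing sequence can be chosen measurably from a countable dense subset of $\cH$.
It is bounded and equivariant, so by (B3) it is constant. The constant is an invariant vector, hence zero.
The function $(x,y)\mapsto\|\psi(x,y,\cdot)\|_\infty$ is invariant, so it is constant by (B3) for the trivial representation.
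\end{proof}

The group $G$ acts isometrically on $L^\infty(B^2,\cH)$ by $(g\beta)(x,y)=\pi(g)\beta(g^{-1}x,g^{-1}y)$,
and this is the dual of an isometric action on $L^1(B^2,\cH)$.
Let $K$ be the set of all $\beta\in L^\infty(B^2,\cH)$ such that $\|\beta\|_\infty\leq1$ and
\begin{equation}\label{eq:primitive}
\beta(y,z)-\beta(x,z)+\beta(x,y)=c(x,y,z)
\end{equation}
almost everywhere.
This set is convex and invariant, and it is compact in the weak$^*$ topology, which we use from now on.
By the cocycle identity,
\[
\Phi(b)=c(b,\cdot,\cdot)
\]
defines a measurable equivariant map $\Phi\colon B\to K$.
Choose a minimal nonempty closed convex invariant subset $K'$ of $K$,
and let $Y$ be the closure of the set of its extreme points, so that $Y$ is a $G$-boundary.

\begin{lemma}\label{lem:unique}
We have $\Phi(b)\in K'$ for almost all $b\in B$.
\end{lemma}

\begin{proof}
By (B2) there is a measurable equivariant map $\Psi\colon B\to K'$.
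Then $\psi(b,x,y)=\Psi(b)(x,y)-c(b,x,y)$ defines an equivariant element of $L^\infty(B^3,\cH)$, and \eqref{eq:primitive} gives
\[
\psi(b,x,\cdot)=\psi(b,x,y)+\psi(b,y,\cdot)
\]
for almost all $(b,x,y)$.
Taking circumcenters and using Lemma~\ref{lem:center}, we get $\psi=0$. Hence $\Phi=\Psi$.
\end{proof}

After removing an invariant null set from $B$, we may assume that $\Phi$ is equivariant everywhere and takes all its values in $K'$.
The next lemma provides an open subset of $K$ whose elements are uniformly close to each other on a fixed part of $B^2$.

\begin{lemma}\label{lem:slice}
For every $\eps>0$ there exist an open set $O\subseteq K$ and a measurable set $C\subseteq B$ such that
\begin{itemize}
\item[(i)] $\nu(C)>0$, $\nu(\Phi^{-1}(O))>0$, and $O\cap Y\neq\varnothing$,
\item[(ii)] for all $\beta,\beta'\in O$ we have $\|\beta(x,y)-\beta'(x,y)\|\leq\eps$ for almost all $(x,y)\in C^2$.
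\end{itemize}
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $4\sqrt{2\delta}\leq\eps$.
Let $L$ be the subspace of $L^1(B,\cH)$ consisting of the functions with integral zero. Its dual is $L^\infty(B,\cH)$ modulo the constants.
Each $\phi\in L$ defines a continuous affine function on $K$ by
\[
\ell_\phi(\beta)=\re\iint\langle\beta(p',p),\phi(p)\rangle\,dp'\,dp.
\]
By \eqref{eq:primitive} we have $\beta(p',p)-c(x,p',p)=\beta(x,p)-\beta(x,p')$.
As $\phi$ has integral zero, it follows that for every $\beta\in K$,
\begin{equation}\label{eq:ell}
\ell_\phi(\beta)-\ell_\phi(\Phi(x))=\re\int\langle\beta(x,p),\phi(p)\rangle\,dp\quad\text{for almost all }x.
\end{equation}

By Lemma~\ref{lem:center}, the function $c(b,x,\cdot)$ has distance $1$ from the constants for almost all $(b,x)$.
Applying \eqref{eq:ell} to $\beta=\Phi(b)$, we see that for almost all $(b,x)$,
some member $\phi$ of a fixed countable dense subset of the unit sphere of $L$ satisfies $\ell_\phi(\Phi(b))-\ell_\phi(\Phi(x))>1-\delta$.
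So a single $\phi$ works on a set of positive measure. For this $\phi$ there is a rational number $s$ such that the sets
\[
O=\{\beta\in K:\ell_\phi(\beta)>s+1-\delta\}
\quad\text{and}\quad
C=\{x\in B:\ell_\phi(\Phi(x))<s\}
\]
satisfy $\nu(\Phi^{-1}(O))>0$ and $\nu(C)>0$.
In particular $O$ meets $K'$.
Since $\ell_\phi$ attains its maximum over $K'$ at an extreme point, $O$ meets $Y$. This proves (i).

For (ii), write $\phi(p)=\|\phi(p)\|u(p)$ with $u$ measurable and $\|u(p)\|=1$,
and let $\rho$ be the probability measure on $B$ with density $p\mapsto\|\phi(p)\|$.
Let $\beta\in O$.
For almost all $x\in C$, \eqref{eq:ell} gives $\re\int\langle\beta(x,p),u(p)\rangle\,d\rho(p)>1-\delta$.
Because $\|\beta\|_\infty\leq1$, this forces
\[
\int\|\beta(x,p)-u(p)\|^2\,d\rho(p)\leq2\delta.
\]
Now \eqref{eq:primitive} reads $\beta(x,y)-c(x,y,p)=\beta(x,p)-\beta(y,p)$. Integrating with respect to $\rho$, we obtain
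\[
\Big\|\beta(x,y)-\int c(x,y,p)\,d\rho(p)\Big\|\leq2\sqrt{2\delta}\leq\frac\eps2
\]
for almost all $(x,y)\in C^2$.
The integral does not depend on $\beta$, so (ii) follows.
\end{proof}

For $f\in G$, define the measurable set
\[
E_f=\{b\in B:\|\Phi(fb)-\Phi(b)\|_\infty\leq1/12\}.
\]
Since $G$ acts isometrically on $L^\infty(B^2,\cH)$, we have $E_{g^{-1}fg}=g^{-1}E_f$ for all $g\in G$.
The following lemma is where further assumptions on $\pi$ and $G$ are needed.
Recall that $G$ is icc if all its nontrivial conjugacy classes are infinite.

\begin{lemma}\label{lem:separation}
Suppose either that $\pi$ is mixing and $G$ is icc, or that $\pi$ is tempered and $G$ is $C^*$-simple.
Then $\nu(\bigcup_{f\in F}E_f)<1$ for every finite $F\subseteq G\setminus\{e\}$.
\end{lemma}

\begin{proof}
Pick a vector $v$ in the essential range of $c$ with $9/10<\|v\|\leq1$.
The set $W\subseteq B^3$ on which $\|c-v\|<1/8$ has positive measure, say $3\kappa$.
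We claim that for $f\in G$,
\begin{equation}\label{eq:nearly-fixed}
\nu(E_f)>1-\kappa\quad\Longrightarrow\quad|\langle\pi(f)v,v\rangle|>1/2.
\end{equation}
Indeed, since $c$ is alternating and $\nu$ is quasi-invariant, we may change one variable at a time to see that
\[
\|\pi(f)c(x,y,z)-c(x,y,z)\|=\|c(fx,fy,fz)-c(x,y,z)\|\leq1/4
\]
for almost all $(x,y,z)\in E_f^3$.
If $\nu(E_f)>1-\kappa$, then $E_f^3\cap W$ has positive measure, so $\|\pi(f)v-v\|\leq1/2$.
Thus $\re\langle\pi(f)v,v\rangle\geq\|v\|^2-1/8>1/2$.

Assume first that $\pi$ is mixing and $G$ is icc. We show that $E_f$ is null for every $f\neq e$.
The set $T=\{g\in G:|\langle\pi(g)v,v\rangle|>1/2\}$ is finite.
If $\nu(E_f)>0$, then (B1) and \eqref{eq:nearly-fixed} show that, with positive probability, $w_n^{-1}fw_n\in T$ for all large $n$.
On the other hand, $(w_n^{-1}fw_n)$ is a Markov chain on the infinite conjugacy class of $f$.
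As $\mu$ has full support and $T$ is finite, the probability of leaving $T$ in one step is bounded below by a positive constant.
So the chain almost surely lies outside $T$ infinitely often, a contradiction.

Assume next that $\pi$ is tempered and $G$ is $C^*$-simple, and suppose that $\bigcup_{f\in F}E_f$ is conull.
Choose $g_1,\dotsc,g_N$ as in \eqref{eq:averaging} with $\eps=1/(4|F|)$.
For each $i$, the sets $g_i^{-1}E_f$ with $f\in F$ cover $B$ up to a null set,
so there are $f_1,\dotsc,f_N\in F$ such that $E=\bigcap_ig_i^{-1}E_{f_i}$ has positive measure.
By (B1) there is $w\in G$ with $\nu(w^{-1}E)>1-\kappa$.
Set $v'=\pi(w)v$. Then \eqref{eq:nearly-fixed} gives $|\langle\pi(g_i^{-1}f_ig_i)v',v'\rangle|>1/2$ for all $i$, and therefore
\[
\frac14<\sum_{f\in F}\frac1N\sum_{i=1}^N|\langle\pi(g_i^{-1}fg_i)v',v'\rangle|^2
\leq\sum_{f\in F}\Big\|\frac1N\sum_{i=1}^N(\pi\otimes\overline\pi)(g_i^{-1}fg_i)\Big\|.
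\]
But $\pi\otimes\overline\pi$ is tempered by Fell's absorption principle, so the right-hand side is less than $1/4$.
This is again a contradiction.
\end{proof}

\begin{proposition}\label{prop:powers-set}
If $\nu(\bigcup_{f\in F}E_f)<1$ for every finite $F\subseteq G\setminus\{e\}$, then $G$ has a Powers set.
\end{proposition}

\begin{proof}
Let $O$ and $C$ be given by Lemma~\ref{lem:slice} for $\eps=1/24$.
Fix $\beta_0\in O\cap Y$, and set
\[
V=\{t\in G:t\beta_0\in O\}.
\]

Condition (i) of Definition~\ref{def:powers} follows from a standard separation argument, as in \cite{Haagerup}.
Choose a continuous function $\chi\colon Y\to[0,1]$ that vanishes outside $O$ and satisfies $\chi(\beta_0)=1$, and let $\eps>0$.
If no convex combination of translates of $\chi$ were everywhere larger than $1-\eps$,
the Hahn--Banach theorem would give a probability measure on $Y$ for which all translates of $\chi$ have integral at most $1-\eps$.
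This is impossible, since $Y$ is a $G$-boundary.
Taking rational coefficients and allowing repetitions, we get $h_1,\dotsc,h_N\in G$ with
$\frac1N\sum_i\chi(h_it\beta_0)>1-\eps$ for all $t\in G$, as required.

For condition (ii), let $F\subseteq G\setminus\{e\}$ be finite.
It is enough to find $g\in G$ with $fgO\cap gO=\varnothing$ for all $f\in F$,
and for this we are free to replace $F$ by a conjugate.
Set $\eta=\frac12\nu(C)\nu(\Phi^{-1}(O))$.
By the hypothesis and (B1), we may then assume that $\nu(\bigcup_{f\in F}E_f)<\eta$.
For $b\notin E_f$, the set
\[
D_f(b)=\{(x,y)\in B^2:\|\Phi(fb)(x,y)-\Phi(b)(x,y)\|>1/12\}
\]
has positive measure. Hence there is $\gamma>0$ such that
\[
B_0=\{b\in B:(\nu\times\nu)(D_f(b))>\gamma\text{ for all }f\in F\}
\]
satisfies $\nu(B_0)>1-\eta$.
By quasi-invariance, there is $\gamma'>0$ such that every set $C'\subseteq B$ with $\nu(C')>1-\gamma'$ satisfies $\nu(C'\cap fC')^2>1-\gamma$ for all $f\in F$.

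Since $\mu$ is symmetric, $w_n$ has the same law as $w_n^{-1}$.
So by (B1) we can fix $n$ such that $\nu(w_nC)>1-\gamma'$ with probability greater than $\nu(C)/2$.
Let $p$ be a random point of $B$ with law $\nu$, independent of $w_n$.
The event that both $\nu(w_nC)>1-\gamma'$ and $\Phi(p)\in O$ has probability greater than $\eta$.
By stationarity, $w_np$ has law $\nu$, so the event that $w_np\notin B_0$ has probability less than $\eta$.
Consequently, there exist $g\in G$ and $b\in B_0$ such that
\[
\nu(gC)>1-\gamma'\quad\text{and}\quad\Phi(b)\in gO.
\]

Suppose now that $\beta\in gO\cap fgO$ for some $f\in F$.
Both $\beta$ and $\Phi(b)$ lie in $gO$, so by Lemma~\ref{lem:slice}~(ii) they differ by at most $1/24$ almost everywhere on $(gC)^2$.
Likewise, both $\beta$ and $\Phi(fb)$ lie in $fgO$, so they differ by at most $1/24$ almost everywhere on $(fgC)^2$.
Thus $D_f(b)$ meets $(gC\cap fgC)^2$ in a null set.
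This is impossible, as these two sets have measure greater than $\gamma$ and $1-\gamma$, respectively.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable group with a unitary representation $\pi$ such that $\Hb(G,\pi)\neq0$.
Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\pi$ is mixing and $G$ has no nontrivial finite normal subgroup,
\item[(b)] $\pi$ is tempered and $G$ is $C^*$-simple.
\end{itemize}
Then $G$ has a Powers set, and $(C^*_r(G,\sigma),\tau)$ is selfless for every $2$-cocycle $\sigma$.
In particular, $C^*_r(G,\sigma)$ has strict comparison and stable rank one.
\end{theorem}

\begin{proof}
The group $G$ is nonamenable, so in both cases $\pi$ has no nonzero invariant vectors.
In case (a), the elements with finite conjugacy class form an amenable normal subgroup,
which is finite by \eqref{eq:inflation} and hence trivial, so $G$ is icc.
The result now follows from Lemma~\ref{lem:separation}, Proposition~\ref{prop:powers-set}, and Theorems~\ref{thm:powers} and~\ref{thm:robert}.
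\end{proof}

\begin{remark}
The proof does not show that $O$ can be moved into small open subsets of $K$, and it produces no element with north-south dynamics.
The tolerance $1/24$ stays fixed as $F$ grows.
It suffices because the norm of $L^\infty(B^2,\cH)$ is invariant and the threshold $1/12$ in Lemma~\ref{lem:separation} is independent of $F$.
\end{remark}

\section{Measure equivalence and free products with amalgamation}\label{sec:me}

Recall that two groups $G$ and $\Lambda$ are \emph{measure equivalent} if they have commuting measure-preserving actions
on a standard $\sigma$-finite measure space $\Omega$, each with a fundamental domain of finite positive measure.
If $Z$ is a fundamental domain for $\Lambda$, then $G$ acts on $Z\cong\Omega/\Lambda$ with a cocycle $\alpha\colon G\times Z\to\Lambda$.
A representation $(\pi,\cH)$ of $\Lambda$ then induces a representation $\operatorname{Ind}\pi$ of $G$ on $L^2(Z,\cH)$,
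given by $(g\xi)(gz)=\pi(\alpha(g,z))\xi(z)$.
Monod and Shalom proved that $\Hb(\Lambda,\pi)$ embeds into $\Hb(G,\operatorname{Ind}\pi)$ \cite[Theorem~4.4]{MS06},
and deduced that $\cC$ is closed under measure equivalence \cite[Section~7]{MS06}.

\begin{corollary}\label{cor:C}
Let $G$ be a group in $\cC$, for example a group that is measure equivalent to an acylindrically hyperbolic group, and let $\sigma$ be a $2$-cocycle on $G$.
Then $C^*_r(G,\sigma)$ is a finite direct sum of matrix algebras over selfless $C^*$-algebras, and it has stable rank one.
If $G$ has no nontrivial finite normal subgroup, then it is selfless.
\end{corollary}

\begin{proof}
An acylindrically hyperbolic group has nonzero second bounded cohomology with coefficients in its regular representation \cite{Hamenstadt,HO},
so its measure equivalence class is contained in $\cC$.
The last statement is Theorem~\ref{thm:main}.
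For the others we use the well-known decomposition over the amenable radical $N$ of $G$, which is finite.

Set $A=C^*_r(G,\sigma)$, and let $D$ be the finite-dimensional algebra spanned by $\lambda_\sigma(N)$.
The group $G$ permutes the minimal central projections of $D$ by conjugation, and the sum over each orbit is central in $A$.
So $A$ is a finite direct sum of matrix algebras over corners $pAp$, where $p$ is a minimal central projection of $D$.
Let $G_p$ be the stabilizer of $p$. Then $p\lambda_\sigma(g)p=0$ for $g\notin G_p$, and $pD\cong M_d(\mathbb{C})$ for some $d$.

For each $h$ in a transversal of $N$ in $G_p$, choose a unitary $z_h\in pD$ such that $u_h=z_h^*\lambda_\sigma(h)$ commutes with $pD$, and take $u_e=p$.
These unitaries of $pAp$ form a projective representation of $G_p/N$, say with cocycle $\omega$, and together with $pD$ they generate $pAp$.
Since $\tau$ is faithful and $\tau(u_h)=0$ for $h\notin N$, we get
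\[
pAp\cong M_d(\mathbb{C})\otimes C^*_r(G_p/N,\omega).
\]
The group $G_p/N$ has finite index in the icc group $G/N$, so it is icc and measure equivalent to $G$.
Hence Theorem~\ref{thm:main} applies to it.
Finally, stable rank one passes to matrix algebras and finite direct sums.
\end{proof}

We turn to the class $\Ct$.
An amalgam $G_0*_HG_1$ is called nondegenerate if $([G_0:H]-1)([G_1:H]-1)\geq2$.
The following proposition is essentially contained in \cite{MS04,MS06}, and we include the short proof.

\begin{proposition}\label{prop:Ctemp}
The class $\Ct$ is closed under measure equivalence.
It contains every nondegenerate amalgam $G_0*_HG_1$ with $H$ amenable,
and every group whose quotient by some amenable normal subgroup is acylindrically hyperbolic.
\end{proposition}

\begin{proof}
For the first statement we must check that $\operatorname{Ind}\pi$ is tempered when $\pi$ is.
If $\pi$ is the regular representation of $\Lambda$, then $\operatorname{Ind}\pi$ is the representation of $G$ on $L^2(\Omega)$,
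which is a multiple of the regular one.
In general, for $v_1,\dotsc,v_k\in\cH$, the matrix-valued function $h\mapsto(\langle\pi(h)v_i,v_j\rangle)_{i,j}$
is a bounded pointwise limit of such functions associated with multiples of the regular representation of $\Lambda$.
By dominated convergence, the coefficient of $\operatorname{Ind}\pi$ at any simple function in $L^2(Z,\cH)$
is then a pointwise limit of positive definite functions associated with multiples of the regular representation of $G$.

Next, let $G=G_0*_HG_1$ be nondegenerate with $H$ amenable, and let $T$ be its Bass--Serre tree.
Let $X$ be the set of ordered pairs of distinct adjacent edges of $T$.
The stabilizers of the action of $G$ on $X$ are amenable, so the representation on $\ell^2(X)$ is tempered.
For distinct ends $x,y$ of $T$, let $m(x,y)$ be the function on $X$ with value $1$ at $(e_1,e_2)$ and $-1$ at $(e_2,e_1)$
whenever $e_1,e_2$ are consecutive edges of the geodesic from $x$ to $y$, and with value $0$ elsewhere.
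For distinct ends $x,y,z$, the function
\[
c(x,y,z)=m(x,y)+m(y,z)+m(z,x)
\]
is supported on six pairs of edges at the center of the tripod, and has norm $\sqrt6$ in $\ell^2(X)$.
It is an alternating equivariant cocycle.
The group $G$ contains two hyperbolic elements without a common fixed end \cite[Proposition~19]{HP},
so by \cite[Theorem~1.1]{MT} the random walk converges to an end of $T$, and the hitting measure has no atoms.
Composing $c$ with the resulting equivariant map $B\to\partial T$ gives a nonzero cocycle on $B^3$, and $G\in\Ct$ by (B4).

Finally, let $N$ be an amenable normal subgroup of a group $G$ such that $G/N$ is acylindrically hyperbolic.
Then the representation of $G$ on $\ell^2(G/N)$ is tempered, and $\Hb(G,\ell^2(G/N))\neq0$ by \eqref{eq:inflation} and \cite{Hamenstadt,HO}.
\end{proof}

\begin{corollary}\label{cor:Ctemp}
Let $G$ be a group in $\Ct$, for example a group that is measure equivalent to a nondegenerate amalgam over an amenable subgroup.
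Then the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is $C^*$-simple,
\item[(ii)] $G$ has a Powers set,
\item[(iii)] $C^*_r(G,\sigma)$ is selfless for every $2$-cocycle $\sigma$,
\item[(iv)] $C^*_r(G)$ is selfless.
\end{itemize}
\end{corollary}

\begin{proof}
The implications (i)~$\Longrightarrow$~(ii)~$\Longrightarrow$~(iii) are Theorems~\ref{thm:main} and~\ref{thm:powers},
(iii)~$\Longrightarrow$~(iv) is trivial, and (iv)~$\Longrightarrow$~(i) follows from Theorem~\ref{thm:robert}.
\end{proof}

\begin{example}
Let $G=G_0*_HG_1$ be nondegenerate with $H$ amenable.
By \cite[Theorem~3.2 and Proposition~3.5]{IO}, the conditions of Corollary~\ref{cor:Ctemp} hold for $G$ precisely when its one-sided kernels are trivial.
For the amalgam itself, selflessness of $C^*_r(G)$ can then also be obtained from the action on the tree by \cite{Ozawa}.
For a group that is only measure equivalent to $G$, no such action is given, but the corollary still applies.

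The amalgam $\Gamma$ of \cite[Section~4]{IO} has a locally finite amalgamated subgroup, so it belongs to $\Ct$.
It has the unique trace property without being $C^*$-simple \cite[Theorem~4.4]{IO}.
Hence $C^*$-simplicity cannot be replaced by the unique trace property in Theorem~\ref{thm:main}~(b),
and part~(a) shows that $\Gamma$ does not belong to $\cC$.
Nevertheless, every $C^*$-simple group that is measure equivalent to $\Gamma$ has a selfless reduced $C^*$-algebra.
\end{example}

\end{document}
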